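# Hölder gradient estimates for kinetic and Kolmogorov $p$-Laplace equations via maximum principle in twisted frames

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded weak solutions of the kinetic $p$-Laplace equation have a Hölder continuous velocity gradient, for every $1<p<\infty$ and in every dimension. The result allows bounded sources, variable coefficients and nonlinear drifts forming a Hörmander cascade of any length. It extends to operators in non-divergence form, including the normalized $p$-Laplacian. The proof doubles the variables in a sequence of twisted frames, whose time scale is slightly longer than the diffusive one. This gives more regularity in the transported variables than scaling predicts, so that at small scales the equation reduces to its parabolic counterpart.

## 1. Introduction

We study the interior regularity of solutions to
$$
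\partial_tu+H(t,z)\cdot Du=\operatorname{div}_v\big(\mathsf c(t,z)\,|D_vu|^{p-2}D_vu\big)+f\qquad\text{in }\Omega\subset\mathbb R\times\mathbb R^N, \tag{1.1}
$$
where $z=(v,x)$. The diffusion acts only on $v\in\mathbb R^d$, and the other variables are reached through the drift. The basic example is the kinetic $p$-Laplace equation
$$
\partial_tu+v\cdot D_xu=\operatorname{div}_v\big(|D_vu|^{p-2}D_vu\big). \tag{1.2}
$$

When there is no variable $x$, the Hölder continuity of the gradient is the classical theorem of DiBenedetto and Friedman [DF]. Our purpose is to prove its kinetic counterpart. The parabolic proof starts by differentiating the equation. Doing so in (1.2) produces the source term $D_xu$, which has order three in the kinetic scaling and is not controlled by the energy.

We work with the following class of drifts.

**Definition 1.1 (Cascades).** Write $z=(x^0,\dots,x^r)$ with $x^i\in\mathbb R^{d_i}$, $v=x^0$, $d=d_0$ and $x=(x^1,\dots,x^r)$. A field $H=(H^0,\dots,H^r)\in C^1(\Omega;\mathbb R^N)$ is a *cascade* if, for $1\le i\le r$,
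$$
D_{x^j}H^i=0\quad\text{for }j<i-1,\qquad \operatorname{rk}D_{x^{i-1}}H^i=d_i\quad\text{in }\Omega .
$$

Every linear drift satisfying Hörmander's condition is a cascade in suitable coordinates [LP]. So is the relativistic transport $(1+|v|^2)^{-1/2}v\cdot D_x$. Our main result reads as follows.

**Theorem 1.2.** *Let $1<p<\infty$, let $H$ be a cascade, let $\mathsf c$ be Lipschitz with $\Lambda^{-1}\le\mathsf c\le\Lambda$, and let $f\in L^\infty(\Omega)$. Let $u\in L^\infty(\Omega)$, with $D_vu\in L^p_{\rm loc}(\Omega)$, solve (1.1) in the sense of distributions. Then $u$ has a continuous representative, and*
$$
D_vu\in C^{\alpha}_{\rm loc}(\Omega)\qquad\text{for some }\alpha=\alpha(d,r,p)>0 .
$$
*The Hölder norm on a compact set is bounded in terms of that set, $p$, $H$, $\mathsf c$, $\|f\|_\infty$ and $\|u\|_\infty$.*

The method does not need the divergence structure. For $p>1$ and $\gamma>-1$, set
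$$
\mathcal L_{\gamma,p}u=|D_vu|^\gamma\Big(\Delta_vu+(p-2)\frac{D^2_vu\,D_vu\cdot D_vu}{|D_vu|^2}\Big).
$$
This is the $p$-Laplacian if $\gamma=p-2$, and the normalized $p$-Laplacian if $\gamma=0$.

**Theorem 1.3.** *Let $H$ be a cascade, let $\mathsf c\in C^\theta(\Omega)$ with $\theta\in(0,1]$ and $\Lambda^{-1}\le\mathsf c\le\Lambda$, and let $f$ be bounded. If $u$ is a bounded continuous viscosity solution of*
$$
\partial_tu+H\cdot Du=\mathsf c\,\mathcal L_{\gamma,p}u+f, \tag{1.3}
$$
*then $D_vu\in C^\alpha_{\rm loc}(\Omega)$ for some $\alpha=\alpha(d,r,p,\gamma,\theta)>0$, with a bound as in Theorem 1.2.*

For homogeneous equations, these local estimates give information at both short and long times.

**Corollary 1.4.** *Let $\mathsf c=1$, $f=0$ and $H=\mathsf Bz$, where $H^0=0$ and $H^i$ depends only on $x^{i-1}$. Let $u$ be a locally bounded solution of (1.3), or of (1.1) with $\gamma=p-2$.*

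1. *If $|u|\le M$ on $(0,\infty)\times\mathbb R^N$, then for all $t>0$, with $\lambda=(tM^\gamma)^{1/(2+\gamma)}$,*
$$
\lambda\|D_vu(t,\cdot)\|_\infty+\lambda^{1+\alpha}\sup_x\,[D_vu(t,\cdot,x)]_{C^\alpha}\le CM .
$$
2. *If $\Omega=\mathbb R^{1+N}$ and $|u|\lesssim 1+|t|^{1/2}+\sum_{i=0}^r|x^i|^{1/(2i+1)}$, then $u$ is an affine function of $v$ alone.*

Hölder continuity of the gradient cannot be upgraded to Lipschitz continuity. Indeed, $u=d\,t+\frac{p-1}{p}|v|^{p/(p-1)}$ solves (1.2), and for $p>2$ its gradient is exactly $C^{1/(p-1)}$. We do not claim that our exponent $\alpha$ is optimal.

The heart of the paper is the two-point estimate
$$
|u(t,z)-u(t,z')|\le C\Big(|v-v'|+\sum_{i=1}^r|x^i-x'^i|^{\frac1{1+i\sigma}}\Big)\qquad\text{for some }\sigma<2. \tag{1.4}
$$
The scaling of the equation corresponds to $\sigma=2$. It is the strict inequality that leads to the continuity of the gradient.

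### 1.1. Relation to previous literature

For linear kinetic equations with measurable coefficients, the De Giorgi theory is developed in [GIMV]. Garain and Nyström [GN] treat nonlinear equations with quadratic growth. The non-divergence theory is very recent; see Hao and Zhang [HZ] and the Aleksandrov estimates in [LMM, L+]. All these results require uniform ellipticity in $v$.

For $p\neq2$, the results on (1.2) that we know of stop at local boundedness [DNZ]; see [AP, Ni] for nonlocal versions. The kinetic normalized $p$-Laplacian arises from the tug-of-war games of [FNV], and we know of no gradient estimate for it. In the parabolic case, Theorem 1.3 with $\mathsf c=1$ and $f=0$ is due to Jin and Silvestre [JS] and to Imbert, Jin and Silvestre [IJS]. We use their theorem in the last step.

Our main tool comes from the work of Porretta and Redaelli [PR] on linear hypoelliptic equations, which builds on [EGZ, FP] and on the Ishii–Lions method [IL, PP]. They rescale and twist the variables, and measure distances in an $\ell^1$ norm. Reflection coupling is used away from the kink of the norm, while on the kink the drift provides the needed sign.

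Three things are added here.

- We minimize over a sequence of frames, with a time scale tied to the distance.
- We introduce an auxiliary velocity, which keeps the test function flat at both points when the gradient degenerates. Flat test functions themselves go back to [OS, JLM].
- We localize through an induction on the size of the modulus of continuity.

Extra regularity in the position variable was also exploited, by different means, in Bowman's work [Bo] on the linear kinetic obstacle problem.

### 1.2. Notations

We write $\zeta=(t,z)$ and $\hat\xi=\xi/|\xi|$. The symbol $D$ denotes the gradient in $z$, and $B_\varrho$ is a ball centred at the origin. The scaling matrix is
$$
\mathcal S(\tau)=\operatorname{diag}(\tau^iI_{d_i})_{0\le i\le r}.
$$

## 2. A model case: the kinetic drift

This section is only motivation and is not used in the proofs.

The zoom $u\mapsto s^{-1}u(s^2t,sv,s^3x)$ preserves (1.2) and the size of $D_vu$. If (1.4) holds, the zoomed solution oscillates in $x$ by $O(s^{(2-\sigma)/(1+\sigma)})$. It is then close, at a power rate, to a solution of the parabolic equation, whose gradient is Hölder continuous.

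To reach (1.4), we measure the difference $(v,x)$ of two points by
$$
|v-x/\tau|+5|x|/\tau .
$$
Suppose that this quantity is of order $\epsilon$.

- Away from the kink $\{v=x/\tau\}$, the gradient of the norm in $v$ has length one, so the diffusion is non-degenerate. Reflection gains almost $\epsilon^{-1}$, while the drift costs $\epsilon/\tau$. This requires $\tau\gg\epsilon^2$.
- On the kink, the drift gains $\epsilon/\tau$. The two points now see different diffusion matrices, but the resulting error is only $\epsilon^{-1+c}$ for some $c>0$. This requires $\tau\ll\epsilon^{2-c}$.

Both conditions hold for $\tau=\epsilon^\sigma$ with $\sigma$ slightly less than $2$. Since $|x|\sim\tau\epsilon$, this gives the exponent $1/(1+\sigma)$.

## 3. General setting, assumptions and statement of the main estimate

### 3.1. Nonlinear diffusions

**Assumptions 3.1.** Fix $\Lambda\ge1$, $\gamma_0\in[0,1)$ and $\theta\in(0,1]$. The function $g\in C^1(\mathbb R_+;\mathbb R_+)$ satisfies
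$$
g(1)=1,\qquad -\gamma_0\le s\,g'(s)/g(s)\le\Lambda .
$$
For $\xi\ne0$, the diffusion matrix is $a(\zeta,\xi)=\Sigma(\zeta,\xi)^2$, where $\Sigma$ is symmetric, $C^1$ in $\xi$, and
$$
|\Sigma|+|\xi||D_\xi\Sigma|+[\Sigma(\cdot,\xi)]_{C^\theta}\le\Lambda\sqrt{g(|\xi|)},\qquad
\Sigma\xi=\varsigma\,\xi\ \text{ with }\ \varsigma\ge\Lambda^{-1}\sqrt{g(|\xi|)} .
$$

After enlarging $\Lambda$, the operator $\mathsf c\,\mathcal L_{\gamma,p}$ satisfies these conditions with $g(s)=s^\gamma$ and $\gamma_0=\max\{0,-\gamma\}$. So does the normalized infinity Laplacian. We fix
$$
\kappa=\frac{\theta(1-\gamma_0)}{60},\qquad\sigma=2-6\kappa,\qquad q=1+\frac2{1-\gamma_0},\qquad\beta=\frac{q-2}{q-1}=\frac{1+\gamma_0}2 .
$$
Let $G(\xi)=1+|\xi|g(|\xi|)$, with $G(0)=1$. We consider the inequality
$$
\big|\partial_tu+H\cdot Du-\nu\Delta_xu-\operatorname{tr}\big(a(\zeta,D_vu)D_v^2u\big)\big|\le K\,G(D_vu). \tag{3.1}
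$$

A $C^2$ function $\varphi$ is called *flat* at $(t_0,v_0,x_0)$ if, near that point and for some $M$,
$$
|\varphi(t,v,x)-\varphi(t,v_0,x)|\le M\big(|v-v_0|^q+|t-t_0|^2+|x-x_0|^2\big).
$$
Since $q\ge3$, both $D_v\varphi$ and $D_v^2\varphi$ then vanish at the point.

**Definition 3.2.** A *solution* of (3.1) is a function of one of two types.

- **(V)** $\nu=0$, and $u$ is continuous and satisfies the two inequalities in (3.1) in the viscosity sense. We only use test functions which, at the contact point, have $D_v\varphi\neq0$ or are flat. In the flat case the second-order term is read as $0$.
- **(C)** $0\le\nu\le\inf g$, the matrix $a$ is continuous up to $\xi=0$, and $u$ is a classical solution.

Viscosity solutions of (1.3) are understood as in (V). For $\gamma\ge0$, this is implied by the usual definition. Type (C) serves to approximate weak solutions.

### 3.2. Change of frame and time scaling

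Fix $\zeta_0\in\Omega$. Let $\mathsf B$ be the matrix whose only nonzero blocks are the subdiagonal blocks $D_{x^{i-1}}H^i(\zeta_0)$, and write $\mathsf B(v,x)=(0,\mathsf B'v+\mathsf B''x)$.

The $(i,j)$ block of $s\,\mathcal S(s)^{-1}DH\,\mathcal S(s)$ is $s^{1+j-i}D_{x^j}H^i$. Hence, for each $\eta>0$, there are a neighbourhood of $\zeta_0$ and $T_0\in(0,1]$ such that
$$
\|s\,\mathcal S(s)^{-1}DH\,\mathcal S(s)-\mathsf B\|\le\eta\quad\text{in that neighbourhood, for all }s\le T_0. \tag{3.2}
$$

**Lemma 3.3 (The twist).** *There are a matrix $J$, a Euclidean norm $|y|_*=(Py\cdot y)^{1/2}$ on the $x$-space, and $c_0>0$ such that, with $E=\mathsf B''+\mathsf B'J$,*
$$
PEy\cdot y\ge2c_0|y|_*^2,\qquad |y|+2|Jy|+c_0^{-1}|JEy|\le|y|_* . \tag{3.3}
$$

*Proof.* The subdiagonal blocks are onto, so the pair $(\mathsf B'',\mathsf B')$ satisfies Kalman's rank condition. By the pole assignment theorem [Wo], there is $J$ such that all eigenvalues of $E$ have positive real part. Lyapunov's equation gives $P$ and $c_0$ satisfying the first inequality. Multiplying $P$ by a large constant gives the second. ∎

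### 3.3. The two-point estimate

**Proposition 3.4.** *Let $H$ be a cascade, let Assumptions 3.1 hold, and let $u$ be a bounded solution of (3.1). Then (1.4) holds on every compact subset of $\Omega$, with $\sigma=2-6\kappa$. The constant depends only on the compact set, $H$, $K$, $\operatorname{osc}u$, $\Lambda$, $\gamma_0$ and $\theta$. In particular, it does not depend on $\nu$.*

## 4. Main proofs

### 4.1. Maximum principle and couplings

**Lemma 4.1.** *For $i=1,2$, let $u_i$ solve an inequality of the form (3.1) with data $H_i,a_i,K_i,G_i$. Assume that both are of type (V), or that both are of type (C) with the same $\nu$. Let $u_1(\zeta_1)-u_2(\zeta_2)-\varphi(\zeta_1,\zeta_2)$ have an interior local maximum, with $\varphi\in C^2$. At that point, set $\xi_1=D_{v_1}\varphi$, $\xi_2=-D_{v_2}\varphi$, and*
$$
\Theta=\sum_{i=1}^2\big(\partial_{t_i}\varphi+H_i\cdot D_{z_i}\varphi-K_iG_i(\xi_i)\big)-\nu\sum_l(\partial_{x_{1,l}}+\partial_{x_{2,l}})^2\varphi .
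$$

*(i) If $\xi_1,\xi_2\ne0$, let $\Sigma_i=\Sigma_i(\zeta_i,\xi_i)$. Then, for every orthogonal matrix $O$,*
$$
\Theta\le\sum_{l=1}^d D^2_{(v_1,v_2)}\varphi\,\big[(\Sigma_1Oe_l,\Sigma_2e_l)\big],
$$
*where the brackets denote evaluation of the quadratic form.*

*(ii) If $\varphi$ is flat in the variable $\zeta_i$ whenever $\xi_i=0$, then*
$$
\Theta\le\sum_{i:\,\xi_i\neq0}\operatorname{tr}\big(a_i(\zeta_i,\xi_i)D^2_{v_i}\varphi\big).
$$

*Proof.* For type (C), the second-derivative test gives $\operatorname{diag}(D^2u_1,-D^2u_2)\le D^2\varphi$. To handle the term in $\nu$, evaluate this on the diagonal directions of $(x_1,x_2)$. For (i), evaluate it also on the vectors $(\Sigma_1Oe_l,\Sigma_2e_l)$. For (ii), use its diagonal blocks. Then subtract the two inequalities.

For type (V), statement (i) follows in the same way from the theorem on sums [CIL, Theorem 3.2], since $a_i$ is continuous near $\xi_i\ne0$. Statement (ii) follows by testing each function separately, with the other point frozen. ∎

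### 4.2. Self-improvement of the modulus

For $T\in(0,1]$, define
$$
\mathsf d_T(z)=|v|+\sum_{i=1}^r\big(T^{-i}|x^i|\big)^{\frac1{1+i\sigma}} .
$$
Note that $\mathsf d_T(z)\ge\min\{1,|z|\}$.

**Lemma 4.2.** *Given $\mathsf B$ and $c_*\in(0,1)$, there are $\eta>0$ and $\epsilon_{\rm osc}\in(0,c_*]$, depending also on $\Lambda,\gamma_0,\theta$, with the following property. Let $U$ solve (3.1) near $\mathcal Q=[-1,1]\times\overline B_2$. Assume that $K\le1$, $|H|\le1$ and $\operatorname{osc}U\le\epsilon_{\rm osc}$ in $\mathcal Q$, and that for some $T\in(0,1]$*
$$
\|\tau\,\mathcal S(T\tau)^{-1}DH\,\mathcal S(T\tau)-\mathsf B\|\le\eta\quad\text{in }\mathcal Q,\ \text{for all }\tau\in(0,1]. \tag{4.1}
$$
*If, for some $\delta>0$,*
$$
U(t,z)-U(t,z')\le\mathsf d_T(z-z')+\delta\quad\text{in }\mathcal Q, \tag{4.2}
$$
*then $U(0,z)-U(0,0)\le c_*\mathsf d_T(z)+\delta$ for all $|z|\le2$.*

*Proof.* The constants $\vartheta,C_1,C_2,c_1,\eta$ below depend only on $\mathsf B$. A small parameter $\epsilon_*$ is fixed last. Generic constants $c,C$ do not depend on $\epsilon_*$, $T$, $\delta$ or $U$.

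**Step 1: the test functions.** For $k\ge0$, let
$$
\epsilon_k=\vartheta^k\epsilon_*,\qquad\tau_k=\epsilon_k^\sigma,\qquad R_k=\epsilon_k^{1-2\kappa}.
$$
Given $z_1,z_2$ and an auxiliary velocity $b\in\mathbb R^d$, define $y_k$ by $y_k^i=(T\tau_k)^{-i}(x_1^i-x_2^i)$, and set
$$
\mathcal N_k=|v_1-b-Jy_k|+2|b-v_2|+|y_k|_* .
$$
By (3.3), $\mathcal N_k$ differs from $|v_1-b|+2|b-v_2|+|y_k|_*$ by at most $\frac12|y_k|_*$. Moreover, $\vartheta^{-1}|y_k|\le|y_{k+1}|\le\vartheta^{-2r}|y_k|$. We fix $\vartheta\le\frac12$ so small that $3|y_k|_*\le|y_{k+1}|_*$. Then
$$
\tfrac12|z_1-z_2|\le\mathcal N_k\le\mathcal N_{k+1}\le C_1\mathcal N_k . \tag{4.3}
$$

Take $\chi\in C^2([0,\infty))$ equal to a multiple of $s^q$ near $0$, with $0<\chi'<1$ on $(0,1)$ and $\chi'=1$ on $[1,\infty)$. Let $\chi_k(s)=\eta\epsilon_k\,\chi(s/(\eta\epsilon_k))$, where $\eta\le\frac18$. As a function of $w\in\mathbb R^d$,
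$$
|D^2\chi_k(|w|)|\le C\epsilon_k^{-1}\,|D\chi_k(|w|)|^\beta . \tag{4.4}
$$
The regularized distance is
$$
\rho_k=\chi_k(|v_1-b-Jy_k|)+2\chi_k(|b-v_2|)+\chi_k(|y_k|_*).
$$
It satisfies $\mathcal N_k-\frac12\epsilon_k\le\rho_k\le\mathcal N_k$.

Let $L_{-1}=1$ and $L_k=L_{k-1}+\epsilon_k^\kappa$, so that $L_k\le2$ for $\epsilon_*$ small. Define
$$
\omega_k(\rho)=\epsilon_k+L_{k-1}\rho+\epsilon_k^{1-\kappa}\frac{\rho}{R_k+\rho}.
$$
Then $1\le\omega_k'\le L_k$, and
$$
-2\epsilon_k^{-1+3\kappa}\le\omega_k''\le-\tfrac14\epsilon_k^{-1+3\kappa}\quad\text{on }[0,R_k]. \tag{4.5}
$$

There is $C_2\ge1$ with the following two properties.

- **(a)** $\mathsf d_T(z_1-z_2)\le C_2\,\omega_k(\rho_k)$ for all $k$ and $b$. Indeed, the $i$-th term of $\mathsf d_T$ equals $(\epsilon_k^{i\sigma}|y_k^i|)^{1/(1+i\sigma)}$, which is at most $\epsilon_k+|y_k^i|$.
- **(b)** If $b=v_2$ and $\vartheta\epsilon_k<\mathsf d_T(z_1-z_2)\le\epsilon_k$, then $\omega_k(\rho_k)\le C_2\,\mathsf d_T(z_1-z_2)$. Indeed, $|v_1-v_2|\le\epsilon_k$ and $|y^i_k|\le\epsilon_k$.

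Set $\phi_0=c_*/C_2$, $\epsilon_{\rm osc}=\phi_0\epsilon_*$, and $\phi(t,z)=\phi_0+C_2(t^2+|z|^2)$. On the set where $|t|\le1$, $|z_1|,|z_2|\le2$ and $|(b,x_2)|\le1$, consider
$$
\Phi_k=U(t,z_1)-U(t,z_2)-\phi(t,b,x_2)\,\omega_k(\rho_k).
$$
We claim that $\Phi_k\le\delta$ for all $k$. The lemma follows by taking $t=0$, $z_2=0$ and $b=0$: use (b) if $0<\mathsf d_T(z_1)\le\epsilon_*$, and the bound on $\operatorname{osc}U$ otherwise. Suppose, for a contradiction, that $\sup_k\max\Phi_k>\delta$.

**Step 2: location of the maximum.** If $k\ge1$ and $\rho_k\ge R_k$, then for $\epsilon_*$ small
$$
\omega_{k-1}(\rho_{k-1})\le\epsilon_k/\vartheta+L_{k-1}\rho_k+\epsilon_k<L_{k-1}\rho_k+\tfrac12\epsilon_k^{1-\kappa}\le\omega_k(\rho_k).
$$
Thus $\Phi_{k-1}>\Phi_k$ at such a point.

Where $\Phi_k>\delta$, uniform continuity of $U$ bounds $|z_1-z_2|$ from below, independently of $k$. By (4.3), $\rho_k\ge R_k$ at these points for all large $k$. Hence the supremum is attained at some finite $k$. Also $k\ge1$, because $\Phi_0\le\operatorname{osc}U-\phi_0\epsilon_*\le0$.

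At every maximum point of this $\Phi_k$, we therefore have $\rho_k<R_k$. Comparison with the index $k+1$ gives
$$
\epsilon_k\le\omega_k(\rho_k)\le\omega_{k+1}(\rho_{k+1})\le\tfrac12\epsilon_k+2C_1\mathcal N_k ,
$$
so $\mathcal N_k>c_1\epsilon_k$ with $c_1=1/(8C_1)$.

If $|t|=1$ or $|(b,x_2)|=1$, then $\phi\ge C_2$, and (a) together with (4.2) gives $\Phi_k\le\delta$. Since $\mathcal N_k\le2R_k$ is small, every maximum point is interior.

We now fix $k$, drop it from the notation, and double the time variable. That is, we maximize $U(t_1,z_1)-U(t_2,z_2)-\varphi$, where
$$
\varphi=\phi(t_2,b,x_2)\,\omega(\rho)+j(t_1-t_2)^2 .
$$
As $j\to\infty$, the maximum points accumulate only at maximum points of $\Phi_k$. For $j$ large we thus get an interior maximum with
$$
\rho<R,\qquad c_1\epsilon<\mathcal N\le2R,
$$
and with $|t_1-t_2|$ as small as we wish.

At this point, put $w=v_1-b-Jy$ and $w'=b-v_2$. Then
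$$
\xi_1=\phi\,\omega'\chi_k'(|w|)\,\hat w,\qquad\xi_2=2\phi\,\omega'\chi_k'(|w'|)\,\hat w' .
$$
The condition $D_b\varphi=0$ reads $\xi_1-\xi_2=\omega\,D_v\phi$. Hence
$$
|\xi_1-\xi_2|\le CR . \tag{4.6}
$$
It follows that $|w'|<\eta\epsilon$. Otherwise we would have $|\xi_2|-|\xi_1|\ge\phi\,\omega'\ge\phi_0$.

We will use two test functions. The first is $\varphi$ with $b$ frozen. The second, $\tilde\varphi$, is obtained by substituting $b=v_2+w'$ with $w'$ frozen:
$$
\tilde\varphi=\phi\big(t_2,z_2+(w',0)\big)\,\Psi(z_1-z_2)+j(t_1-t_2)^2,\qquad\Psi=\omega\circ\tilde\rho .
$$
Here $\tilde\rho$ is $\rho$ regarded as a function of $z_1-z_2$. Since $D_b\varphi=0$, the two test functions have the same first derivatives at the maximum. For both, the quantity $\Theta$ of Lemma 4.1 satisfies
$$
\Theta\ge\phi\,\omega'\,\mathcal D-C,\qquad\mathcal D=\big(H(t_2,z_1)-H(t_2,z_2)\big)\cdot D\tilde\rho . \tag{4.7}
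$$
We have used that $j$ is large, that $\nu\le1$, and that the term in $\nu$ equals $\nu\,\omega\,\Delta_x\phi$.

**Step 3: the drift.** Let $\bar z=(v_1-v_2,y)=\mathcal S(T\tau)^{-1}(z_1-z_2)$ and $n=\chi_k'(|w|)\hat w$. By (4.1),
$$
\tau\mathcal D=(\mathsf B\bar z+\mathsf e)\cdot\Big(n,\ \chi_k'(|y|_*)\frac{Py}{|y|_*}-J^{\top}n\Big),\qquad|\mathsf e|\le\eta|\bar z| .
$$
Since $|\bar z|\le CR$, we always have
$$
\mathcal D\ge-CR/\tau=-C\epsilon^{-1+4\kappa}. \tag{4.8}
$$

Suppose now that $|w|<\eta\epsilon$, and take $\eta\le c_1/6$. Then $|y|_*\ge c_1\epsilon/2\ge\eta\epsilon$, so $\chi_k'(|y|_*)=1$. Moreover, $\mathsf B\bar z=(0,Ey+\mathsf B'(w+w'))$. By (3.3),
$$
\tau\mathcal D\ge2c_0|y|_*-|JEy|-C_{\mathsf B}\,\eta\,(\epsilon+|y|_*)\ge\tfrac12c_0|y|_* ,
$$
once $\eta$ is fixed small enough in terms of $\mathsf B$. Hence
$$
\mathcal D\ge c\,\epsilon/\tau=c\,\epsilon^{-1+6\kappa}\qquad\text{if }|w|<\eta\epsilon . \tag{4.9}
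$$

**Step 4: the diffusion.** Let $Z=D_v^2\Psi$. By (4.4) and (4.5), $|Z|\le C/\epsilon$. For $h_1,h_2\in\mathbb R^d$,
$$
D^2_{(v_1,v_2)}\tilde\varphi\,[(h_1,h_2)]\le\phi\,Z(h_1-h_2)\cdot(h_1-h_2)+C(|h_1|^2+|h_2|^2). \tag{4.10}
$$
We set $m=\epsilon^{\theta/4}$ and distinguish three cases. Note that $R\le\epsilon^{3/4}$, and that $g(s)\le Cs^{-\gamma_0}$ for bounded $s$.

*Case 1: $|w|\ge\eta\epsilon$.* Here $c\le|\xi_i|\le C$, so $|\Sigma_1-\Sigma_2|\le CR^\theta$. We use the reflection $O=I-2\hat w\otimes\hat w$. Since $\hat w=\hat\xi_1$,
$$
\Sigma_1O-\Sigma_2=-2\varsigma\,\hat w\otimes\hat w+(\Sigma_1-\Sigma_2),\qquad Z\hat w=\omega''\hat w .
$$
Lemma 4.1(i) applied to $\tilde\varphi$, with (4.10) and (4.5), gives
$$
\Theta\le4\phi\,\varsigma^2\omega''+CR^\theta/\epsilon+C\le-c\,\epsilon^{-1+3\kappa}+C\epsilon^{-1+3\theta/4}.
$$
For $\epsilon_*$ small, this contradicts (4.7) and (4.8).

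*Case 2: $|w|<\eta\epsilon$ and $|\xi_1|\ge m$.* By (4.6), the segment from $\xi_1$ to $\xi_2$ lies in $\{|\xi|\ge m/2\}$. Therefore
$$
|\Sigma_i|\le Cm^{-1/2},\qquad|\Sigma_1-\Sigma_2|\le CR^\theta m^{-3/2}.
$$
Lemma 4.1(i) applied to $\tilde\varphi$, with the synchronous coupling $O=I$, gives
$$
\Theta\le C\epsilon^{-1}R^{2\theta}m^{-3}+Cm^{-1}\le C\epsilon^{-1+3\theta/4}.
$$
Since $3\theta/4>6\kappa$, this contradicts (4.7) and (4.9).

*Case 3: $|w|<\eta\epsilon$ and $|\xi_1|<m$.* Now $|\xi_2|<2m$, and we use $\varphi$ with $b$ frozen. It depends on $v_1$ only through $\chi_k(|v_1-b-Jy|)$, and on $v_2$ only through $\chi_k(|b-v_2|)$. If $\xi_1=0$, then $w=0$, and $\varphi$ is flat in $\zeta_1$. If $\xi_2=0$, then $w'=0$, and $\varphi$ is flat in $\zeta_2$.

By (4.4) and (4.5), $|D^2_{v_i}\varphi|\le C\epsilon^{-1}|\xi_i|^\beta$. Lemma 4.1(ii) gives
$$
\Theta\le C\epsilon^{-1}m^{\beta-\gamma_0}=C\epsilon^{-1+\theta(1-\gamma_0)/8}\le C\epsilon^{-1+7\kappa}.
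$$
This again contradicts (4.7) and (4.9), which proves the claim. ∎

### 4.3. Proof of Proposition 3.4

Fix $\zeta_0$ and the corresponding matrix $\mathsf B$. Apply Lemma 4.2 with $c_*=2^{-2-\Lambda}$ to obtain $\eta$ and $\epsilon_{\rm osc}$. Let $\mathcal B_\varrho$ denote balls in $\mathbb R^{1+N}$ centred at $\zeta_0$. Choose $\varrho$ so that $\mathcal B_{2\varrho}\Subset\Omega$ and (3.2) holds in $\mathcal B_{2\varrho}$. For $\lambda\le1$, set
$$
\mu=\max\Big\{1,\frac{\operatorname{osc}u}{\epsilon_{\rm osc}}\Big\},\qquad T_\lambda=\frac{\lambda^2}{g(\mu/\lambda)},\qquad\mathsf m_\lambda(z)=\mu\,\mathsf d_{T_\lambda}(z/\lambda).
$$
Assumptions 3.1 give
$$
\lambda^2(\lambda/\mu)^\Lambda\le T_\lambda\le\mu^{\gamma_0}\lambda^{2-\gamma_0},\qquad T_{2\lambda}\le2^{2+\Lambda}T_\lambda .
$$
In particular, $\mathsf m_{2\lambda}\ge c_*\mathsf m_\lambda$.

Given a point $(\bar t,\bar z)$, the function
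$$
U(t,z)=\mu^{-1}u(\bar t+T_\lambda t,\ \bar z+\lambda z)
$$
solves an inequality of the form (3.1). Its drift is $T_\lambda H/\lambda$, and its diffusion matrix is $a(\cdot,\mu\xi/\lambda)/g(\mu/\lambda)$. The function $g$ becomes $g(\mu s/\lambda)/g(\mu/\lambda)$, the viscosity becomes $\nu/g(\mu/\lambda)$, and the constant $K$ becomes $K\max\{T_\lambda,\lambda\}$. Assumptions 3.1 and the type of solution are preserved.

Since $T_\lambda/\lambda\to0$, there is $\lambda_0\le\varrho/3$, depending only on the data, such that the following holds for $\lambda\le\lambda_0$. We have $T_\lambda\le\min\{\lambda,T_0\}$, and for $(\bar t,\bar z)\in\mathcal B_{2\varrho-3\lambda}$ the function $U$ satisfies all the hypotheses of Lemma 4.2 except possibly (4.2).

Fix $\delta>0$, and consider the statement
$$
u(t,z)-u(t,z')\le\mathsf m_\lambda(z-z')+\delta\qquad\text{for all }(t,z),(t,z')\in\mathcal B_{2\varrho-3\lambda}. \tag{$P_\lambda$}
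$$
We have $\mathsf m_\lambda(z)\ge\mu\min\{1,|z|/\lambda\}$. Hence $(P_\lambda)$ holds for all sufficiently small $\lambda$, by uniform continuity of $u$.

Suppose that $(P_\lambda)$ holds, with $\lambda\le\lambda_0/2$. If $(\bar t,\bar z)\in\mathcal B_{2\varrho-6\lambda}$, then $U$ satisfies (4.2) with $\delta/\mu$ in place of $\delta$. Lemma 4.2 gives
$$
u(\bar t,z)-u(\bar t,\bar z)\le c_*\mathsf m_\lambda(z-\bar z)+\delta\qquad\text{for }|z-\bar z|\le2\lambda .
$$
The same inequality holds for $|z-\bar z|>2\lambda$, because $c_*\mu\ge\operatorname{osc}u$. Thus $(P_{2\lambda})$ holds.

By induction, $(P_{\lambda_0})$ holds for every $\delta>0$. Letting $\delta\to0$ gives (1.4) in $\mathcal B_\varrho$. A covering argument concludes the proof. ∎

## 5. Main applications: continuity of the gradient

We use the following parabolic result.

**Theorem 5.1** ([IJS, Theorem 1.1 and Section 5]). *Let $p>1$, $\gamma>-1$ and $\mathsf c_0\in[\Lambda^{-1},\Lambda]$. Given continuous data, bounded by $M$, on the parabolic boundary of $(-1,1]\times B_1\subset\mathbb R\times\mathbb R^d$, there is a viscosity solution of $\partial_th=\mathsf c_0\mathcal L_{\gamma,p}h$ that is continuous on the closed cylinder and takes these data. Moreover,*
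$$
[Dh(0,\cdot)]_{C^{\alpha_0}(B_{1/2})}\le C(d,p,\gamma,\Lambda,M)
$$
*for some $\alpha_0=\alpha_0(d,p,\gamma)\in(0,1)$.*

The exponent can be taken independent of $M$ by homogeneity. The notion of solution in [IJS] is that of [OS], and it implies (V).

### 5.1. Proof of Theorem 1.3

We prove the conclusion for every solution of type (V) of (3.1) whose diffusion is $\mathsf c\,\mathcal L_{\gamma,p}$. Constants are uniform for base points $\bar\zeta=(\bar t,\bar v,\bar x)$ in a compact set.

Let $X$ solve $\dot X=(H^1,\dots,H^r)(t,\bar v,X)$ with $X(\bar t)=\bar x$. For small $s$, and for $|t|,|v|\le2$ and $|x|\le1$, define
$$
U(t,z)=s^{-1}\Big[u\big(\bar t+s^2t,\ (\bar v,X(\bar t+s^2t))+s\,\mathcal S(s^2)z\big)-u(\bar\zeta)\Big].
$$
Put $\varepsilon=s^{2\kappa}$ and $\mathsf c_0=\mathsf c(\bar\zeta)$. Then $U$ solves (3.1) with constant $sK$, and with a coefficient $\tilde{\mathsf c}$ such that $|\tilde{\mathsf c}-\mathsf c_0|\le Cs^\theta\le C\varepsilon$. Its drift satisfies $|\tilde H^0|\le Cs$ and, by the cascade structure, $|\tilde H|\le C$.

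For $i\ge1$ we have
$$
\frac{1+2i}{1+i\sigma}-1\ge\frac{2-\sigma}3=2\kappa .
$$
Hence Proposition 3.4 gives
$$
|U(t,v,x)-U(t,v',x')|\le C|v-v'|+C\varepsilon . \tag{5.1}
$$
The last term is absent when $x=x'$.

**Step 1: $U$ is bounded.** On $[-1,2)\times\overline B_1\times\overline B_1$, maximize
$$
U-M(|v|^q+|x|^2)-\frac{M'}{2-t}.
$$
By (5.1), for $M$ large the maximum has $|v|,|x|<1$. At that point the test function is flat or has nonzero $v$-gradient. Its diffusion term is bounded, because $|\mathcal L_{\gamma,p}|v|^q|\le C|v|$. If $t>-1$, the equation gives $M'/9\le C(M)$, which fails for $M'$ large.

So the maximum is attained at $t=-1$, and $U(t,0)\le U(-1,0)+C$ for $|t|\le1$. The same argument applies to $-U$. Since $U(0,0)=0$, we get $|U|\le C$ for $|t|\le1$. In the original variables, this bound and (1.4) show that $u$ is locally Hölder continuous in all variables, with exponent $\beta_0=1/(1+2r)$.

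**Step 2: comparison with the parabolic equation.** Let $h$ be given by Theorem 5.1 with boundary data $U(t,v,0)$. We claim that
$$
|U(0,v,0)-h(0,v)|\le C\varepsilon\qquad\text{for }|v|\le1. \tag{5.2}
$$
Maximize
$$
U(t_1,v_1,x)-h(t_2,v_2)-\varepsilon^{1-q}|v_1-v_2|^q-M\varepsilon|x|^2-\frac{M'\varepsilon}{1-t_2}-j(t_1-t_2)^2
$$
over the domain of $U$ and over $(t_2,v_2)\in[-1,1)\times\overline B_1$. By (5.1), for $M$ large the maximum has $|x|<1$ and $|v_1-v_2|\le C\varepsilon$. Also $t_1-t_2\to0$ as $j\to\infty$.

Suppose that $(t_2,v_2)$ is not on the parabolic boundary. We apply Lemma 4.1, regarding $h$ as a solution with zero drift that is independent of $x$. Here $\xi_1=\xi_2=\xi$ is bounded, and
$$
\Theta\ge M'\varepsilon/4-C\varepsilon .
$$
If $v_1=v_2$, part (ii) gives $\Theta\le0$. Otherwise, part (i) with $O=I$ gives
$$
\Theta\le C\big|\sqrt{\tilde{\mathsf c}}-\sqrt{\mathsf c_0}\big|^2\,|\xi|^{-\gamma_0}\,\varepsilon^{-1}|\xi|^\beta\le C\varepsilon .
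$$
Both are impossible for $M'$ large.

Hence $(t_2,v_2)$ is on the parabolic boundary, and by (5.1) the maximum is at most $C\varepsilon+o(1)$ as $j\to\infty$. Evaluating at $t_1=t_2=0$, $v_1=v_2$ and $x=0$ gives one half of (5.2). The other half follows by changing signs.

**Step 3: conclusion.** By Theorem 5.1 and (5.2), on the ball $\{|v|\le s^\kappa\}$ the function $U(0,\cdot,0)$ differs from an affine function by at most
$$
C\big(s^{2\kappa}+s^{\kappa(1+\alpha_0)}\big)\le Cs^{\kappa(1+\alpha_0)} .
$$
Set $\ell=s^{1+\kappa}$ and $\alpha_1=\kappa\alpha_0/(1+\kappa)$. On the ball $\{|v-\bar v|\le\ell\}$, the function $u(\bar t,\cdot,\bar x)$ is then within $C\ell^{1+\alpha_1}$ of an affine function. This holds for all small $\ell$ and all base points. By Campanato's characterization, $u(t,\cdot,x)\in C^{1,\alpha_1}_{\rm loc}$, locally uniformly in $(t,x)$.

Finally, comparing $D_vu$ with difference quotients of step $\ell$ gives
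$$
|D_vu(\zeta)-D_vu(\zeta')|\le C\ell^{\alpha_1}+C\ell^{-1}|\zeta-\zeta'|^{\beta_0}.
$$
Optimizing in $\ell$ proves the theorem, with $\alpha=\beta_0\alpha_1/(1+\alpha_1)$. ∎

### 5.2. Proof of Theorem 1.2

By Section 5.1, it is enough to show that $u$ agrees almost everywhere with a solution of type (V), with $\gamma=p-2$ and $K=\|f\|_\infty+\|D_v\mathsf c\|_\infty$. Fix a cylinder $\mathcal Q=(t_-,t_+)\times B\Subset\Omega$, where $B$ is a ball.

**Step 1: regularization.** Let $A(\xi)=|\xi|^{p-2}\xi$, and set
$$
A_n(\xi)=g_n(|\xi|)\,\xi,\qquad g_n(s)=\Big(\frac{s^2+n^{-2}}{1+n^{-2}s^2}\Big)^{\frac{p-2}2},\qquad\nu_n=\frac{\inf g_n}{n}.
$$
Then $DA_n=g_n\,(I+e_n\,\hat\xi\otimes\hat\xi)$, where
$$
e_n(s)=\frac{s\,g_n'(s)}{g_n(s)}=(p-2)\Big(\frac{s^2}{s^2+n^{-2}}-\frac{s^2}{s^2+n^2}\Big).
$$
The function $e_n$ lies between $0$ and $p-2$, and $|se_n'|\le|p-2|$.

Denote by a subscript $\delta$ the mollification in $(t,z)$. The matrices $\mathsf c_\delta DA_n$ satisfy Assumptions 3.1 with $g=g_n$, $\theta=1$ and $\gamma_0=\max\{0,2-p\}$, uniformly in $n$ and $\delta$. Let $u_{n,\delta}$ solve
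$$
\partial_tu_{n,\delta}+H\cdot Du_{n,\delta}=\operatorname{div}_v\big(\mathsf c_\delta A_n(D_vu_{n,\delta})\big)+\nu_n\Delta_xu_{n,\delta}+f_\delta\quad\text{in }\mathcal Q,
$$
with $u_{n,\delta}=u_\delta$ on the parabolic boundary. This equation is uniformly parabolic, and its flux is smooth with bounded derivative in the gradient. It therefore has a weak solution, which is classical in the interior [LSU, Chapter V]. This is a solution of type (C), and it is bounded by $\|u\|_\infty+(t_+-t_-)\|f\|_\infty$.

**Step 2: convergence.** By Friedrichs' commutator lemma,
$$
\partial_tu_\delta+H\cdot Du_\delta=\operatorname{div}_v(\mathsf c_\delta F)+f_\delta+r_\delta,\qquad F=\frac{(\mathsf cA(D_vu))_\delta}{\mathsf c_\delta},
$$
where $r_\delta\to0$ in $L^2(\mathcal Q)$. Also $F\to A(D_vu)$ in $L^{p'}(\mathcal Q)$.

Write $\xi=D_vu_{n,\delta}$ and $\xi'=D_vu_\delta$, and let
$$
s_0=1+2|\xi'|+(6|F|)^{1/(p-1)} .
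$$
This function is bounded for fixed $\delta$, and it is bounded in $L^p$ uniformly in $\delta$.

Where $|\xi|\ge s_0$, we have $\hat\xi\cdot(\xi-\xi')\ge\frac13|\xi-\xi'|$. For $n$ large, we also have there $|A_n(\xi)|\ge\frac12s_0^{p-1}\ge3|F|$. Hence $(A_n(\xi)-F)\cdot(\xi-\xi')\ge0$ on this set. Where $|\xi|<s_0$, we use the monotonicity of $A_n$. In both cases,
$$
(A_n(\xi)-F)\cdot(\xi-\xi')\ge-2s_0\,|A_n(\xi')-F| .
$$
Test the difference of the two equations with $u_{n,\delta}-u_\delta$. Since $\operatorname{div}H$ is bounded and $\nu_n\Delta_xu_\delta\to0$, Gronwall's lemma gives
$$
\limsup_{n\to\infty}\|u_{n,\delta}-u_\delta\|_{L^2}^2\le C\|r_\delta\|_{L^2}^2+C\|s_0\|_{L^p}\,\|A(D_vu_\delta)-F\|_{L^{p'}} .
$$
The right-hand side tends to $0$ as $\delta\to0$. We can thus choose a diagonal sequence $u_l=u_{n_l,\delta_l}$, with $n_l\to\infty$ and $\delta_l\to0$, that converges to $u$ in $L^2(\mathcal Q)$.

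**Step 3: the limit.** By Proposition 3.4, the functions $u_l$ satisfy (1.4) locally, uniformly in $l$. Their fluxes are then locally bounded. By the equation, each mollification of $u_l$ in $z$ is Lipschitz in $t$, uniformly in $l$. So the sequence is equicontinuous, and it converges locally uniformly to a representative of $u$.

It remains to pass to the limit in the viscosity sense. For a test function with $D_v\varphi\ne0$, this is the usual stability argument, since $DA_n\to DA$ locally uniformly away from $0$.

A test function that is flat and touches from above can be replaced by
$$
\varphi(t,v_0,x)+M\big(|v-v_0|^q+|t-t_0|^2+|x-x_0|^2\big).
$$
For $M$ large, this function touches strictly and has the same first derivatives at the contact point. Its diffusion term is bounded by $C|v-v_0|$, uniformly in $n$, so it vanishes in the limit. Contact from below is symmetric. Hence $u$ is a solution of type (V). ∎

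### 5.3. Proof of Corollary 1.4

By Section 5.2, weak solutions are viscosity solutions. Note also that $T\,\mathcal S(T)^{-1}\mathsf B\,\mathcal S(T)=\mathsf B$ for all $T>0$.

For (1), fix $(t_0,z_0)$, and let $T=t_0/2$ and $\lambda=(TM^\gamma)^{1/(2+\gamma)}$. The function
$$
M^{-1}u\big(t_0+Tt,\ e^{Tt\mathsf B}z_0+\lambda\,\mathcal S(T)z\big)
$$
solves the same equation for $|t|<2$ and is bounded by $1$. Apply Theorem 1.3 near the origin and scale back.

For (2), the functions $u_R(t,z)=R^{-1}u(R^2t,R\,\mathcal S(R^2)z)$ solve the same equation and are locally bounded, uniformly in $R\ge1$. Applying (1.4) to $u_R$ gives, for fixed points and $R$ large,
$$
|u(t,v,x)-u(t,v,x')|\le CR\sum_{i=1}^r\big(R^{-1-2i}|x^i-x'^i|\big)^{\frac1{1+i\sigma}} .
$$
Since $\sigma<2$, the right-hand side tends to $0$ as $R\to\infty$. In the same way, the Hölder bound for $D_vu_R$ shows that $D_vu$ is constant. Thus $u=\xi\cdot v+\psi(t)$, and the equation forces $\psi$ to be constant. ∎
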